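\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\hol}{\mathfrak{hol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{\bf Formal equivalence at a vanishing Bishop invariant in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By theorems of Moser and of Huang and Yin, formally equivalent real analytic surfaces in $\C^2$ with a vanishing Bishop invariant are biholomorphic. We determine what remains of this for real analytic $n$-manifolds in $\C^n$, with no assumption on the Moser invariant. For $n=3$, formal equivalence implies $C^\infty$ CR equivalence of the local hulls, but it does not imply biholomorphic equivalence. For $n\ge4$, it implies $C^k$ equivalence for every finite $k$, but not $C^\infty$ equivalence. One formal class can contain a continuum of holomorphic classes, which no countable set of Borel invariants separates. We also extend the Huang--Yin convergence theorem to all dimensions and all Moser invariants: every formal equivalence converges, unless the manifold has infinitesimal automorphisms along an open set of nearby complex tangents.
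\end{abstract}

\section{Introduction and statements of main results}

We compare formal, smooth and holomorphic equivalence for real analytic $n$-manifolds in $\C^n$ near a complex tangent where the Bishop invariant is zero. The local study of complex tangents began with Bishop \cite{Bis}. At an elliptic one, there are holomorphic coordinates $(z,w,t)\in\C\times\C\times\C^m$, $m=n-2$, in which the manifold is
\begin{equation}\label{bishop}
w=z\bar z+\lambda(z^2+\bar z^2)+A(z,\bar z,\re t),\qquad \im t=B(z,\bar z,\re t).
\end{equation}
Here $A$ and $B$ vanish to third order, and $\lambda\in[0,1/2)$ is the Bishop invariant.

For $0<\lambda<1/2$, Moser and Webster \cite{MW} obtained a convergent normal form in every dimension. Their method does not apply to $\lambda=0$. For surfaces with $\lambda=0$, Moser \cite{Mos} introduced an invariant $s\in\{3,4,\dots,\infty\}$ and proved that $s=\infty$ characterizes the quadric $w=|z|^2$ up to biholomorphism. Huang and Yin \cite{HY1} settled the case $s<\infty$. They found a complete formal normal form, and proved that every formal equivalence between two such real analytic surfaces converges. Thus formal and holomorphic equivalence agree at all elliptic complex tangents in $\C^2$.

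For $\lambda=0$ and $n\ge3$, Huang \cite{Hu}, extending Huang--Krantz \cite{HK}, proved that the local hull of holomorphy is real analytic up to its boundary. The recent survey \cite{GS} reports a classification with $\lambda=0$ for surfaces; a different generalization, to real codimension two, is studied in \cite{HY2,Bur}. Germs that are formally but not holomorphically equivalent are known at hyperbolic and parabolic complex tangents \cite{MW,Gon,AG}. They are also known among nonminimal hypersurfaces in $\C^2$ \cite{KS}, where formal equivalence still implies smooth equivalence \cite{KLS}. We know of no earlier example of the form \eqref{bishop}.

From now on $\lambda=0$. By Proposition \ref{flat}, we may assume that $M$ is given by
\begin{equation}\label{form}
w=H(z,\bar z,t):=|z|^2+2\re\phi(z,t),\quad t\in\R^m,\qquad
\phi\in z^2\C\{z,t\},\quad \phi_{zz}(0,0)=0.
\end{equation}
The complex tangents of $M$ are the points $(0,0,t)$. The \emph{Moser invariant} $s$ is the vanishing order of $\phi(z,0)$. When $n\ge3$, the condition $s=\infty$ no longer singles out the quadric, and this case is our main concern.

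The local hull is the manifold with boundary
\[
\widehat M=\{(z,w,t)\in\C\times\R\times\R^m:\ w\ge H(z,\bar z,t)\}.
\]
We call $M$ and $M'$ \emph{$C^k$-equivalent} if there is a germ of a diffeomorphism $(\widehat M,0)\to(\widehat M',0)$, of class $C^k$ up to the boundary and CR in the interior. A biholomorphism restricts to such a map. The Taylor series of a $C^\infty$ equivalence is a formal equivalence. Our main results are as follows.

\begin{theorem}\label{pos}
Let $M,M'\subset\C^n$ be formally equivalent real analytic germs with a vanishing Bishop invariant at $0$.
\begin{itemize}
\item[(a)] They are $C^k$-equivalent for every finite $k$.
\item[(b)] If $n=3$, they are $C^\infty$-equivalent.
\item[(c)] If $s<\infty$, they are biholomorphic.
\end{itemize}
\end{theorem}

\begin{theorem}\label{neg}
{\rm(a)} Let $n\ge3$ and $d\ge3$, and let $(b_l)_{l\ge1}$ be any sequence of positive numbers. To each real formal series $\kappa(T)=\sum_{l\ge1}\kappa_lT^l$ with $|\kappa_l|\le b_l$ one can attach a real analytic germ $M^\kappa\subset\C^n$ of the form \eqref{form}, with $\phi=t_1z^d\cdot(\text{unit})$, so that the following hold.
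\begin{itemize}
\item All the $M^\kappa$ are formally equivalent.
\item Every formal equivalence $M^\kappa\to M^{\kappa'}$ has the $w$-component
\[
w\exp\big(2(\kappa-\kappa')(t_1^2w^{d-2})\big).
\]
\item $M^\kappa$ and $M^{\kappa'}$ are biholomorphic if and only if $\kappa-\kappa'$ converges.
\end{itemize}
{\rm(b)} For every $n\ge4$ there are real analytic germs of the form \eqref{form} that are formally equivalent but not $C^\infty$-equivalent.
\end{theorem}

The best conclusion that formal equivalence allows is therefore: holomorphic equivalence for $n=2$, smooth equivalence for $n=3$, and equivalence of every finite order of smoothness for $n\ge4$. Since $(b_l)$ is arbitrary, no Gevrey or other a priori bound can be imposed on the formal equivalences.

Let $\hol(M,P)$ denote the space of germs at $P$ of holomorphic vector fields whose real part is tangent to $M$.

\begin{theorem}\label{conv}
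Let $M\subset\C^n$ be real analytic with a vanishing Bishop invariant at $0$, and with any Moser invariant $s\le\infty$. Suppose that $\hol(M,P)=0$ for a dense set of complex tangents $P$ near $0$. Then every formal equivalence from $(M,0)$ to a real analytic germ converges.
\end{theorem}

For $n=2$ the hypothesis is equivalent to $s<\infty$ by \cite{HY1}, and we recover the Huang--Yin convergence theorem. Theorem \ref{conv} applies, for instance, to $w=|z|^2+2t\re(z^3+z^5)$ in $\C^3$, which has $s=\infty$ (Remark \ref{example}). Its hypothesis cannot be replaced by $\hol(M,0)=0$ (Remark \ref{last}).

\begin{corollary}\label{borel}
For $n\ge3$, no countable family of Borel functions of the Taylor coefficients of $\phi$ is a complete system of biholomorphic invariants. This fails already within one formal class.
\end{corollary}

The positive results come from a blow-up in the variables $(w,t)$. After it, a Lyapunov--Schmidt reduction turns the mapping problem into finitely many analytic equations. The return to the hull uses conformal maps of the attached discs, as in \cite{HK,Hu,HY1}. The examples become equivalent to one model after the blow-up, and they differ by a rotation angle that need not descend. The truncation which keeps them analytic is adapted from Gabrielov's counterexample to nested approximation \cite{Ga}.

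We do not characterize the individual germs with $s=\infty$ whose formal class is a single holomorphic class. In particular, we leave open whether real algebraic germs have this property.

\section{A convergent pseudo-normal form and the shape of formal maps}

We write $\zeta$ for $\bar z$ and treat it as an independent variable. For a power series $u$, the series $u^*$ is obtained by conjugating the coefficients and exchanging $z$ and $\zeta$. We call $u$ \emph{real} if $u^*=u$. Primes never denote derivatives. The \emph{norm} of a series on a polydisc is the sum of the maxima of the moduli of its terms; the series of finite norm form a Banach algebra. Put
\[
\rho=z\zeta+\phi+\phi^*-w.
\]

The formal version of the next statement for surfaces is in \cite{Mos}, and the embedding into $\C\times\R^{n-1}$ is due to \cite{HK,Hu}. We need convergence of the precise form \eqref{form}, so we give a proof.

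\begin{proposition}\label{flat}
Every real analytic germ \eqref{bishop} with $\lambda=0$ is biholomorphic to a germ of the form \eqref{form}.
\end{proposition}

\begin{proof}
A dilation replaces $A,B$ by $A_\delta=\delta^{-2}A(\delta\,\cdot)$ and $B_\delta=\delta^{-1}B(\delta\,\cdot)$, which vanish at $\delta=0$. Give $z,\zeta,t$ weight $1$ and $w$ weight $2$. Work on the polydisc with radius $1/2$ in $w$ and radius $1$ in the other variables. We seek series
\[
f=z+z^2f_1,\qquad g=w+g_1,\qquad h=t+h_1
\]
in $(z,w,t)$, a series $\phi(z,t)$, and multipliers $e_1,e_2$ in $(z,\zeta,w,t)$, such that
\begin{align*}
ff^*+A_\delta\big(f,f^*,\tfrac{h+h^*}2\big)-g-(1+e_1)\rho&=0,\\
\tfrac{h-h^*}{2i}-B_\delta\big(f,f^*,\tfrac{h+h^*}2\big)-e_2\rho&=0.
\end{align*}
We require that $g_1,\phi$ have weight $\ge3$, that $h_1$ have weight $\ge2$, and that $e_1$ have weight $\ge1$. We also require $\phi(0,t)=0$, $h_1(0,w,t)$ purely imaginary, and $e_2$ real. The left sides define an analytic map of real Banach spaces. Its first component has weight $\ge3$, and its second is real of weight $\ge2$. It vanishes when $\delta$ and all unknowns are zero, and its derivative in the unknowns there is
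\[
\Big(z\zeta(zf_1+\zeta f_1^*)-g_1-\phi-\phi^*-e_1(z\zeta-w),\ \ \tfrac{h_1-h_1^*}{2i}-e_2(z\zeta-w)\Big).
\]

Since $\|w\|=\frac12\|z\zeta\|$, a Neumann series shows that every element of the algebra is uniquely
\[
u_0\cdot(z\zeta-w)+u_1(z,w,t)+\zeta u_2(\zeta,w,t),
\]
with $u_0,u_1,u_2$ of finite norm. This division respects weights. The remainder of the first component is $(wzf_1-g_1-\phi)+(w\zeta f_1^*-\phi^*)$. Its second bracket can be prescribed and determines $f_1$ and $\phi$; its first bracket then determines $g_1$. A real remainder is uniquely of the form $(h_1-h_1^*)/2i$. So the derivative is an isomorphism, and the implicit function theorem gives a solution for small $\delta>0$.

The map $(f,g,h)$ is a local biholomorphism from $\{w=|z|^2+2\re\phi,\ t\in\R^m\}$ onto the dilated germ. Finally, translate $z$ by the critical point of $|z|^2+2\re\phi(z,t)$, and $w$ by the critical value. Both are analytic in $t$, and the result has the form \eqref{form}.
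\end{proof}

The following lemma extends an observation of \cite{HY1} for surfaces.

\begin{lemma}\label{shape}
Let $F=(f,g,h):M\to M'$ be a formal equivalence between germs \eqref{form}. Then $g$ and $h$ are real series in $(w,t)$, and
\begin{equation}\label{basic}
\rho'(f,f^*,g,h)=E\rho
\end{equation}
for a real unit $E$. Moreover $f(0,0,t)=0$, $g=w\cdot(\text{unit})$, $f_z(0)\ne0$, $\det h_t(0)\neq0$, and
\begin{equation}\label{restr}
\phi'\big(f(z,0,t),h(0,t)\big)=E(z,0,0,t)\,\phi(z,t).
\end{equation}
\end{lemma}

\begin{proof}
Each component $u$ of $(g,h)$ satisfies $u(z,H,t)=u^*(\zeta,H,t)$. Subtract the real part of $u(0,w,t)$. If something remains, its part $u_0$ of lowest weight satisfies $u_0(z,z\zeta,t)=u_0^*(\zeta,z\zeta,t)$. Monomials of higher degree in $z$ than in $\zeta$ occur only on the left. So $u_0$ is a series in $(w,t)$ that is both real and purely imaginary, a contradiction.

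Division by $\rho$ gives \eqref{basic}. Its linear part gives $dg(0)=E(0)\,dw$, so $E$ is a unit. Differentiating \eqref{basic} in $z$ and $\zeta$ shows that $F$ pulls the ideal $(\rho',\rho'_z,\rho'_\zeta)=(z,\zeta,w)$ back into $(\rho,\rho_z,\rho_\zeta)=(z,\zeta,w)$. Hence $f(0,0,t)=g(0,t)=0$, and the invertibility of $dF(0)$ gives $f_z(0)\neq0$ and $\det h_t(0)\neq0$. Setting $\zeta=w=0$ in \eqref{basic} gives \eqref{restr}.
\end{proof}

Conversely, an invertible map with $g,h$ real series in $(w,t)$ that satisfies \eqref{basic} is an equivalence.

Let $a\in\{0,1,\dots,\infty\}$ be the vanishing order of $\phi$ in the variables $t$. By \eqref{restr}, applied to $F$ and $F^{-1}$, both $s$ and $a$ are formal invariants. We have $a=0$ exactly when $s<\infty$. If $a=\infty$, then $M$ and $M'$ are the same quadric, Theorem \ref{pos} is trivial, and the field $iz\partial_z$ violates the hypothesis of Theorem \ref{conv}. So we assume $a<\infty$ in the next two sections.

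\section{Reduction to a finite system, proofs of Theorems \ref{pos}(c) and \ref{conv}}

We use two approximation theorems. Let $\Omega(p,y)$ be a real analytic map germ at $(0,y_0)$, and let $\hat y(p)$ be a real formal solution of $\Omega(p,\hat y(p))=0$ with $\hat y(0)=y_0$. By Artin \cite{Ar}, there are convergent solutions that agree with $\hat y$ to any prescribed order. By Tougeron \cite{To}, there is a $C^\infty$ solution whose Taylor series is $\hat y$.

Fix a formal equivalence $F=(f,g,h):M\to M'$. After a linear change in the target, $f_z(0)=1$ and $h_t(0)$ is the identity.

If $a=0$, put $X=w$, $q=t$ and $\epsilon=1$. If $a\ge1$, make the same real linear change of $t$ in source and target, so that the part of $\phi$ of degree $a$ in $t$ is a nonzero series in $z$ at $t=(1,0,\dots,0)$. Then put
\begin{equation}\label{blow}
t=\tau(1,\eta),\qquad w=\tau^aX,\qquad q=(\tau,\eta),\qquad\epsilon=\tau^a.
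\end{equation}
In both cases write $p=(X,q)$. Then $\phi=\epsilon\psi(z,q)$, and $\rho$ becomes
\[
R=z\zeta+\epsilon(\psi+\psi^*-X),\qquad \psi(z,0)=bz^d+\cdots,\quad b\ne0.
\]
Here $d\ge2$, and $d\ge3$ if $a=0$. Define $\psi'$ and $R'$ in the same way.

By Lemma \ref{shape}, $F$ lifts to an invertible formal map $(f,X',q')$ in the variables $(z,p)$. Indeed, for $a\ge1$ we have $h=\tau\nu\cdot(1,\eta')$, where $\nu,\eta'$ are real series in $p$ with $\nu(0)=1$ and $\eta'(0)=0$. We take $q'=(\tau\nu,\eta')$ and $X'=X(g/w)\nu^{-a}$; the differential at $0$ is triangular and invertible. Put $v=\nu^a$ if $a\ge1$, and $v=1$ if $a=0$. Write
\[
f=\epsilon\beta(p)+zU(z,p),\qquad \mu(p)=U(0,p),\qquad\text{so that }\beta(0)=0,\ \mu(0)=1.
\]
Reducing \eqref{basic} modulo $\epsilon$ gives $E=UU^*+\epsilon V$ with $V$ real. Then \eqref{basic} reads $\epsilon\cF=0$, where
\begin{equation}\label{F}
\begin{split}
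\cF={}&\beta\zeta U^*+\beta^*zU+\epsilon\beta\beta^*
+v\big(\psi'(f,q')+\psi'(f,q')^*-X'\big)\\
&-UU^*(\psi+\psi^*-X)-VR.
\end{split}
\end{equation}
Let $y=(\beta,\mu,X',q')$ if $a=0$, and $y=(\beta,\mu,X',\nu,\eta')$ if $a\ge1$. We regard $y$ as a real vector, and $\cF$ as a function of $U,V,p,y$. Let $\hat y(p)$ be the formal series that comes from $F$, and let $y_0=\hat y(0)$.

\begin{proposition}\label{red}
There are convergent series $\cU(z,p,y)$ and $\cV(z,\zeta,p,y)$ at $(0,y_0)$, with $\cU(0,p,y)=\mu$ and $\cV$ real, and a real analytic map $\Omega(p,y)$, such that:
\begin{itemize}
\item[(i)] $\cF(\cU,\cV,p,y)$ is a polynomial in $(z,\zeta)$ with coefficient vector $\Omega(p,y)$;
\item[(ii)] $U=\cU(z,p,\hat y(p))$, $V=\cV(z,\zeta,p,\hat y(p))$, and $\Omega(p,\hat y(p))=0$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the restrictions $U_0,V_0$ of $U,V$ to $p=0$ converge.} Put $f_0=zU_0$. At $p=0$, the coefficient of $z\zeta$ in \eqref{F} gives $V_0(0)=0$. Setting $\zeta=0$ then gives
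\[
\psi'(f_0,0)=\big(U_0+\epsilon(0)V_0(z,0)\big)\psi(z,0).
\]
In particular $\psi'(z,0)=z^db'(z)$ with $b'(0)=b$.

If $a\ge1$, this equation is $U_0^{d-1}b'(zU_0)=\psi(z,0)/z^d$, and $U_0$ converges by the implicit function theorem.

If $a=0$, the curve $H(z,\zeta,0)=0$ has two branches $\zeta=\chi(z)$ and $z=\bar\chi(\zeta)$, where $\chi$ has order $d-1\ge2$. The map $(f_0,f_0^*)$ sends them to the corresponding branches for $M'$. Thus $f_0$ conjugates $\bar\chi\circ\chi$ to $\bar\chi'\circ\chi'$. By B\"ottcher's theorem \cite[\S9]{Mil}, both germs are holomorphically conjugate to $z^D$, where $D=(d-1)^2$. An invertible formal series commuting with $z^D$ is linear, as its first nonlinear term shows. So $f_0$ converges.

In both cases $V_0$ is a quotient of convergent series by \eqref{F}, so it converges.

\emph{Step 2: the linearized equation.} Write $U=U_0\cdot(\mu+\alpha)$ and $V=V_0+W$, with $\alpha\in z\C[[z]]$ and $W$ real. At $p=0$, $y=y_0$, $\alpha=W=0$, the derivative of $\cF$ in $(\alpha,W)$ is
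\[
L(\alpha,W)=\alpha K+\alpha^*K^*-W\,R|_{p=0},
\]
where $R|_{p=0}=z\zeta+O(3)$ and
\[
K=f_0\psi'_z(f_0,0)-U_0U_0^*(\psi+\psi^*)|_{q=0}=(d-1)bz^d-\bar b\zeta^d+O(d+1).
\]
Let $L_0$ be the operator obtained by dropping the terms $O(3)$ and $O(d+1)$. Let $\mathcal N$ be the space of real series in the ideal $(z^{d+1},z\zeta,\zeta^{d+1})$, and let $\Pi$ be the projection onto $\mathcal N$ that discards the finitely many other monomials.

The operator $L_0$ is a bijection onto $\mathcal N$: the pure powers of $z$ determine $\alpha$, and the mixed terms then determine $W$. The series $z^d\alpha$ and $z\zeta W$ have at least the order of $L_0(\alpha,W)$. On the bidisc of radius $r$,
\[
r^d\|\alpha\|+r^2\|W\|\le C\|L_0(\alpha,W)\|,
\]
with $C$ independent of $r$. Hence $(\Pi L-L_0)L_0^{-1}$ raises the order and has norm $O(r)$. So $\Pi L$ is bijective on formal series, and also on the Banach spaces for a fixed small $r$.

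\emph{Step 3.} For such $r$, $\cF$ is an analytic map of Banach spaces near the base point. The implicit function theorem solves $\Pi\cF=0$ by analytic $\cU,\cV$, and this gives (i). The pairs $(U,V)$ and $(\cU,\cV)|_{y=\hat y(p)}$ both solve $\Pi\cF=0$ with $y=\hat y(p)$, and they agree at $p=0$. If they differed, the terms of lowest order in $p$ of their difference would give a nonzero formal element of $\ker\Pi L$. This proves (ii).
\end{proof}

For any function $y(p)$ with values near $y_0$, let $F_y=(\epsilon\beta+z\,\cU,X',q')$ and $E_y=\cU\cU^*+\epsilon\cV$. By (i),
\begin{equation}\label{back}
R'\circ F_y-E_yR=\epsilon\cdot\big(\text{the polynomial with coefficients }\Omega(p,y(p))\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{pos}(c)]
Here $a=0$ and $p=(w,t)$. By Artin's theorem, $\Omega=0$ has a convergent solution $y$ with the same $1$-jet as $\hat y$. By \eqref{back}, $F_y$ is a biholomorphism from $M$ to $M'$.
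\end{proof}

\begin{proof}[Proof of Theorem \ref{conv}]
Suppose that $F$ diverges. The substitution \eqref{blow} sends distinct monomials to distinct monomials, and multiplies degrees by at most $a+2$. So the lift of $F$ diverges too, and by Proposition \ref{red}(ii) so does $\hat y$.

We claim that $\Omega_y(p,\hat y(p))$ has rank less than $\dim y$. Let $y$ be a convergent solution that agrees with $\hat y$ to order $N$. Then
\[
0=\Omega(p,y)-\Omega(p,\hat y)=J\cdot(y-\hat y),
\]
where the matrix $J$ agrees with $\Omega_y(p,\hat y)$ to order $N$. If the claim were false, $J$ would have a nonzero minor of size $\dim y$ for large $N$. This would force $\hat y=y$.

Now apply Artin's theorem to $\Omega=0$ together with the vanishing of all minors of $\Omega_y$ of size $\dim y$. We obtain a convergent solution $y$ with the same $1$-jet as $\hat y$, and a nonzero real convergent vector $\dot y(p)$ with $\Omega_y(p,y)\dot y=0$. The map $F_y$ is a local biholomorphism in $(z,p)$. For real $\sigma$, \eqref{back} gives $R'\circ F_{y+\sigma\dot y}=E_{y+\sigma\dot y}R+O(\sigma^2)$. Hence
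\[
Z=(dF_y)^{-1}\,\partial_\sigma F_{y+\sigma\dot y}\big|_{\sigma=0}
\]
is a holomorphic vector field near $(z,p)=0$. Where $\epsilon\neq0$, its real part is tangent to $\{R=0,\ p\text{ real}\}$. It is not identically zero, because there the components of $y$ can be read off linearly from $F_y$.

Where $\epsilon\ne0$, the variables $(z,p)$ are holomorphic coordinates on $\C^n$. Thus $\hol(M,P)\ne0$ at every point $P$ with $z=X=0$, $q$ real and small, and $\epsilon\neq0$. These points form a relatively open set of complex tangents with $0$ in its closure. This contradicts the hypothesis.
\end{proof}

\begin{remark}\label{example}
We check the hypothesis for $w=|z|^2+2t\re(z^3+z^5)$. Near a complex tangent with $t\ne0$, the coordinates $(tz,t^2w,c=t^{-2})$ give $H=z\zeta+z^3+\zeta^3+c(z^5+\zeta^5)$. Let $f\partial_z+g\partial_w+h\partial_c$ be a nonzero tangent field. As in Lemma \ref{shape}, $g,h$ are real series in $(w,c)$, and
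\[
H_zf+H_\zeta f^*+h\,(z^5+\zeta^5)-g=e\,(H-w).
\]
Expand in $w$, and let $k$ be the least index with $(f_k,g_k,h_k,e_k)\neq0$. The coefficient of $w^k$ gives $g_k=0$, $f_k=z\alpha$, and
\[
\alpha(2z^3-\zeta^3+O(5))+\alpha^*(2\zeta^3-z^3+O(5))+(\alpha+\alpha^*-e_k)H=-h_k(z^5+\zeta^5).
\]
Comparing degrees shows that $h_k\neq0$ and $e_k=-\frac12h_k(z^2+\zeta^2)+O(3)$. In the coefficient of $w^{k+1}$, the linear terms give $f_{k+1}|_{z=0}=0$. The coefficient of $z^2$ then gives $h_k=0$, a contradiction.
\end{remark}

\section{Conformal maps of the attached discs, proof of Theorem \ref{pos}(a),(b)}

The next lemma corrects an approximate equivalence along the set of complex tangents to an equivalence of hulls.

\begin{lemma}\label{smooth}
Let $2\le N\le\infty$. Let
\[
f=\sum f_{ij}(t)z^iw^j,\qquad g=\sum g_j(t)w^j,\qquad h=\sum h_j(t)w^j
\]
be formal series in $(z,w)$ whose coefficients are smooth on a common neighborhood of $0\in\R^m$. Assume that $g,h$ are real, that $f_{00}=g_0=0$ and $h_0(0)=0$, and that $(f,g,h)$ has invertible differential at $0$. Suppose that, for each $t$, the series $\rho'(f,f^*,g,h)|_{w=H}$ has order at least $N+2$ in $(z,\zeta)$. Then $M$ and $M'$ are $C^k$-equivalent for $1\le k\le N/2$.
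\end{lemma}

\begin{proof}
By Borel's lemma, realize $g,h$ as smooth real functions of $(w,t)$. Also choose a smooth function $\Phi(\xi,r,t)$, holomorphic in $\xi$, whose Taylor series in $r$ is $r^{-1}f(r\xi,r^2,t)$. The coefficient of $z\zeta$ in the hypothesis gives $g_1(0)=|f_{10}(0)|^2>0$. So $(g,h)$ is a local diffeomorphism preserving $\{w\ge0\}$. The functions $r'=r\sqrt{g(r^2,t)/r^2}$ and $t'=h(r^2,t)$ are smooth in $(r,t)$.

The domain $D_{r,t}=\{|\xi|<2:\ r^{-2}H(r\xi,r\bar\xi,t)<1\}$ is an analytic perturbation of the unit disc $\Delta=D_{0,0}$. Its normalized Riemann map $\sigma_{r,t}:\Delta\to D_{r,t}$ extends to a fixed larger disc and is analytic in $(r,t)$; compare \cite{Hu}. To see this, write $\sigma=\xi(1+\gamma(\xi))$ with $\gamma(0)$ real, and solve $r^{-2}H(r\sigma(\xi),r\bar\sigma(1/\xi),t)=1$ in absolutely convergent Laurent series on $2/3\le|\xi|\le3/2$. The linearization $\gamma\mapsto\gamma(\xi)+\bar\gamma(1/\xi)$ is an isomorphism onto the series that are real on $|\xi|=1$.

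Define $\sigma'$ for $M'$ in the same way, and put
\[
\Psi=(\sigma'_{r',t'})^{-1}\circ(r\Phi/r')\circ\sigma_{r,t}.
\]
This function is smooth, and holomorphic in $\xi$ near $\overline\Delta$. It is a rotation when $(r,t)=0$. By hypothesis, $|\Psi|^2=1+O(r^N)$ on $\partial\Delta$. Let $c(r,t)$ be its unique zero in $\Delta$, and write
\[
\Psi=\frac{\xi-c}{1-\bar c\xi}\,e^{\Lambda},\qquad
\Psi_0=\frac{\xi-c}{1-\bar c\xi}\,e^{i\im\Lambda|_{\xi=0}}.
\]
Since $\re\Lambda=O(r^N)$ on $\partial\Delta$, the Taylor coefficients of $\Lambda$ in $r$ of order less than $N$ are purely imaginary and independent of $\xi$. Hence $\Psi-\Psi_0=O(r^N)$. For $w=r^2>0$ set
\[
\tilde f(z,w,t)=r'\,\sigma'_{r',t'}\circ\Psi_0\circ\sigma_{r,t}^{-1}(z/r),
\]
and set $\tilde f(0,0,t)=0$. Then $(\tilde f,g,h)$ maps each attached disc of $M$ conformally onto an attached disc of $M'$. It is a bijection of the germs of hulls.

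For every finite $N_1\le N$, the estimate on $\Psi-\Psi_0$ gives
\[
\tilde f=\sum_{i+2j\le N_1}f_{ij}(t)z^iw^j+r^{N_1+1}S(z/r,r,t)
\]
with $S$ smooth. On the hull $z/r$ is bounded, and a derivative in $z$, $w$ or $t$ costs at most two powers of $r$. So the derivatives of the remainder of order at most $N_1/2$ tend to zero with $r$. Therefore the map is $C^k$ up to the boundary. Its differential at $0$ is invertible, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pos}(a)]
Let $N=2k$. The order condition in Lemma \ref{smooth} is a finite system of real analytic equations in $t$ and finitely many of the $f_{ij},g_j,h_j$. By Lemma \ref{shape}, the formal equivalence gives a formal solution with $f_{00}=g_0=0$. Artin's theorem gives an analytic solution with the same $1$-jet, and Lemma \ref{smooth} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pos}(b)]
By part (c) we may assume $1\le a<\infty$. Since $m=1$, we have $q=\tau=t$. Tougeron's theorem gives a smooth solution $y(X,t)$ of $\Omega=0$ with Taylor series $\hat y$. From $F_y$ we obtain functions
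\[
\tilde f=t^a\beta+z\,\cU,\qquad \tilde g=(t\nu)^aX',\qquad\tilde h=t\nu,\qquad \tilde E=E_y,
\]
which are smooth in $(X,t)$ and holomorphic in $(z,\zeta)$. By \eqref{back} they satisfy \eqref{basic} with $w=t^aX$. By Proposition \ref{red}(ii), their Taylor series at the origin are $f,g,h,E$ with $w=t^aX$.

Expand these functions in $(z,\zeta,X)$ only. All coefficients are smooth functions of $t$ on one interval. The Taylor series at $t=0$ of any coefficient of $X^j$ is divisible by $t^{aj}$. As $t$ is a single variable, the coefficient itself is $t^{aj}$ times a smooth function on that interval.

We may therefore rewrite the expansions as formal series in $(z,\zeta,w)$ with smooth coefficients. They satisfy \eqref{basic} for $t\ne0$, and by continuity for all $t$. Differentiating \eqref{basic} in $z$ at $z=\zeta=w=0$ shows that $f_{00}(t)$ is a critical point of $H'$ in $z$. So $f_{00}=0$, and then $g_0=0$. The differential at $0$ is that of $F$. Lemma \ref{smooth} with $N=\infty$ completes the proof.
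\end{proof}

\section{Twisted models, proofs of Theorem \ref{neg} and Corollary \ref{borel}}

In this section $t$ stands for $t_1$, the variable $x\in\R^{n-3}$ collects the other $t_j$, and $w=tX$. Let
\[
\cS=\C[[z,\zeta,tX,t,x]]\subset\C[[z,\zeta,X,t,x]]
\]
be the subring of series that descend to the variables $(z,\zeta,w,t,x)$. We write $u_1\equiv u_2$ when $u_1-u_2\in\cS$. An element of $\cS$ converges in one set of variables if and only if it converges in the other. For a real series $\chi$, put $R[\chi]=z\zeta+t(\chi-X)$. For a unit $U$, we write $\arg U$ for the imaginary part of $\log U$.

\begin{lemma}\label{twist}
Let $\chi(z,\zeta,X,t,x)\in(z,\zeta)^3$ and $\theta(X,t,x)$ be real series with $\theta(0)=0$. There is a unique pair of series $U(z,X,t,x)$ and $\psi(z,t,x)\in(z^3)$ such that $U(0)=1$, $\arg U|_{z=0}=\theta$, and
\begin{equation}\label{tw}
R[\chi](zU,\zeta U^*,X,t,x)=E\cdot R[\psi+\psi^*]
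\end{equation}
for some series $E$. If $\chi,\theta$ converge, so do $U,\psi,E$. If $\chi,\theta\in\cS$, then $U,E\in\cS$.
\end{lemma}

\begin{proof}
Write $U=e^{i\theta+\gamma}$, where $\gamma|_{z=0}$ is real and $\gamma(0)=0$. Setting $t=0$ in \eqref{tw} gives $E=UU^*+tV$ with $V$ real. With $\Sigma=\psi+\psi^*$ and $\omega=\gamma+\gamma^*$, equation \eqref{tw} becomes
\begin{equation}\label{fix}
\Sigma-X\omega+z\zeta V=\chi(zU,\zeta U^*,X,t,x)+X(e^\omega-1-\omega)-(e^\omega-1)\Sigma-tV(\Sigma-X).
\end{equation}
Give $X$ weight $2$ and the other variables weight $1$. The terms of weight $2$ force $V(0)=0$. For the moment, ask only that $\psi\in(z)$ have weight $\ge3$.

Call the left side $\Gamma$. Sorting monomials shows that $(\psi,\gamma,V)\mapsto\Gamma$ is a bijection onto the real series of weight $\ge3$ in the ideal $(z,\zeta,X)$. The right side lies in the same space, so \eqref{fix} is a fixed point equation for $\Gamma$. A change of weight $\ge k$ in $\Gamma$ changes $\psi$ in weight $\ge k$, and $\gamma,V$ in weight $\ge k-2$. It therefore changes the right side in weight $\ge k+1$. So there is a unique formal solution, the limit of the iteration that starts at $\Gamma=0$. Setting $\zeta=X=0$ in \eqref{tw} gives
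\begin{equation}\label{psi}
\chi(zU,0,0,t,x)=E\psi\qquad(\zeta=X=0),
\end{equation}
so $\psi\in(z^3)$.

Suppose that $\chi,\theta$ converge. Use the polydisc with radius $\delta^2$ in $X$ and $\delta$ in the other variables. Then $\|\Sigma\|\le\|\Gamma\|$ and $\|\gamma\|,\|V\|\le\delta^{-2}\|\Gamma\|$. On the ball $\|\Gamma\|\le\delta^{5/2}$, the right side of \eqref{fix} has norm $O(\delta^3)$ and Lipschitz constant $O(\delta^{1/2})$. So the iteration converges in norm for small $\delta$.

Finally, $\Gamma\in\cS$ implies $V\in\cS$ and $\gamma\in t\cS$. If $\chi,\theta\in\cS$, the right side of \eqref{fix} is then in $\cS$. So the iteration stays in $\cS$.
\end{proof}

Fix $d\ge3$, and put $R_0=R[z^d+\zeta^d]$. For convergent $\theta$, apply Lemma \ref{twist} with $\chi=z^d+\zeta^d$, and call the solution $(U_\theta,\psi_\theta)$. By \eqref{psi}, $\psi_\theta=z^d\cdot(\text{unit})$. Define
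\[
M_\theta:\ w=|z|^2+2t\re\psi_\theta(z,t,x),\qquad \Phi_\theta=(zU_\theta,X,t,x).
\]
Thus $\Phi_\theta$ carries the blow-up of $M_\theta$ to the model $\{R_0=0\}$. The complex tangents of $M_\theta$ have $s=\infty$ where $t=0$, and $s=d$ elsewhere.

The model has many symmetries. For a real series $\kappa(w,t,x)$ with $\kappa(0)=0$, put
\[
D_\kappa=(e^\kappa z,\ e^{d\kappa}X,\ e^{(2-d)\kappa}t,\ x).
\]
Then $R_0\circ D_\kappa=e^{2\kappa}R_0$. The map $D_\kappa$ multiplies $w$ by $e^{2\kappa}$. It preserves the ring $\cS$ and the function
\[
I=t^2w^{d-2}.
\]

\begin{lemma}\label{class}
Let $\theta,\theta'$ be convergent real series vanishing at $0$.
\begin{itemize}
\item[(i)] If $\theta\equiv\theta'\circ D_\kappa$, then there is a formal equivalence $M_\theta\to M_{\theta'}$. It converges if $\kappa$ does.
\item[(ii)] Let $F=(f,g,h,x'):M_\theta\to M_{\theta'}$ be a formal equivalence. Then there are a sign $\varepsilon$ and a real series $\ell(w,t,x)$ with $\ell(0)>0$ such that
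\[
g=\ell^2w,\qquad h=\varepsilon\ell^{2-d}t,\qquad \theta\equiv\theta'(\varepsilon\ell^dX,h,x').
\]
The series $f$ is determined by $(g,h,x')$ up to finitely many choices. The same holds for formal equivalences between any two complex tangents near $0$ with $t=0$, with all series expanded at those points.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\Sigma'=\psi_{\theta'}+\psi_{\theta'}^*$. Then $R[\Sigma']\circ D_\kappa=e^{2\kappa}R[\chi]$, where $\chi=e^{-d\kappa}\,\Sigma'\circ D_\kappa\in\cS$. Apply Lemma \ref{twist} to this $\chi$ and to the angle $\theta-\theta'\circ D_\kappa\in\cS$. We get $\psi$, and a map $\Psi=(zU,X,t,x)$ with $U,E\in\cS$. So $D_\kappa\circ\Psi$ descends to a formal equivalence from $\{w=|z|^2+2t\re\psi\}$ to $M_{\theta'}$. It converges if $\kappa$ does.

It remains to identify $\psi$. The map $D_\kappa^{-1}\circ\Phi_{\theta'}\circ D_\kappa\circ\Psi$ has the form $(z\tilde U,X,t,x)$, with $\tilde U(0)=1$ and
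\[
\arg\tilde U|_{z=0}=\theta'\circ D_\kappa+(\theta-\theta'\circ D_\kappa)=\theta.
\]
It pulls $R_0$ back to a multiple of $R[\psi+\psi^*]$. By the uniqueness in Lemma \ref{twist}, $\psi=\psi_\theta$.

(ii) Center $x$ and $x'$ at the two base points. By \eqref{restr}, $h(0,t,x)$ is $t$ times a unit. Hence $h=t\nu$ for a real unit $\nu(X,t,x)$, and $X'=g/h$ is $X$ times a unit. So $F$ lifts to $\tilde F=(f,X',h,x')$. The map $\Phi_{\theta'}\circ\tilde F\circ\Phi_\theta^{-1}$ has the form $(t\beta+zU,X',t\nu,x')$, where $\beta$ is independent of $z$, $\beta(0)=0$ and $U$ is a unit. It multiplies $R_0$ by a unit. As in Section 3, this means that \eqref{F} vanishes with $\epsilon=t$, $v=\nu$ and $\psi=\psi'=z^d$.

Setting $\zeta=X=t=x=0$ there gives $\nu(0)U_0^{d-1}=\overline{U_0(0)}$. So $U_0$ is a constant $\mu_0$, and $\nu(0)\mu_0^d=|\mu_0|^2$. Put
\[
\mu=\mu_0\,(\nu(0)/\nu)^{1/(d-2)},\qquad X''=\nu X'/(\mu\mu^*).
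\]
Then $\nu\mu^d=\mu\mu^*$, and so
\[
R_0(\mu z,\mu^*\zeta,X',t\nu)=\mu\mu^*R_0(z,\zeta,X'',t).
\]
Divide $\beta$ and $U$ by $\mu$. We obtain \eqref{F} with $v=1$ and with $X''$ in place of $X'$, and now $(\beta,\,U-1,\,V,\,X''-X)$ vanishes at $X=t=x=0$.

If this tuple is not zero, its part $(\dot\beta,\dot U,\dot V,\dot X)$ of lowest order in $(X,t,x)$ satisfies
\[
\dot\beta\zeta+\dot\beta^*z-\dot X+\dot U\big((d-1)z^d-\zeta^d\big)+\dot U^*\big((d-1)\zeta^d-z^d\big)-z\zeta\dot V=0.
\]
The terms of degree at most one in $(z,\zeta)$ give $\dot X=\dot\beta=0$. The pure powers of $z$ give $(d-1)\dot U=\dot U^*|_{\zeta=0}$, which forces $\dot U=0$ because $d\ge3$. Then $\dot V=0$, a contradiction.

We conclude that $g=t\nu X'=\mu\mu^*w$ and
\begin{equation}\label{conj}
f\cdot U_{\theta'}(f,X',h,x')=\mu z\,U_\theta.
\end{equation}
Put $\ell=\sqrt{g/w}\in\cS$. Then $\mu=\omega\ell$ with the constant $\omega=\mu_0/|\mu_0|$, and $\omega^d=\varepsilon$ is $\pm1$. This gives $\nu=\varepsilon\ell^{2-d}$ and $X'=\varepsilon\ell^dX$. Equation \eqref{conj} determines $f$ from $(g,h,x')$ and $\omega$, and shows that $z$ divides $f$. Compare the arguments of the coefficients of $z$ in \eqref{conj}. Up to a constant,
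\[
\theta-\theta'(X',h,x')=\arg f_z(0,w,t,x)\in\cS.\qedhere
\]
\end{proof}

We use two simple facts about $\cS$. First, $X^jI^l\in\cS$ whenever $l\ge j$. Second, expand an element of $\cS$ that is independent of $z,\zeta$ in powers of $(t,x)$. Then every coefficient is a polynomial in $X$, and the coefficient of order zero is a constant. Below, $[\,\cdot\,]_{<j}$ denotes the Taylor polynomial of degree less than $j$ in $I$.

\begin{proof}[Proof of Theorem \ref{neg}(a)]
Put $c_j=\exp\big(-jd(b_1+\dots+b_j)\big)/j!$, and define
\[
\Theta(X)=\sum_{j\ge1}c_jX^j,\qquad
\theta_\kappa=\sum_{j\ge1}c_jX^j\big[e^{jd\kappa(I)}\big]_{<j},\qquad M^\kappa=M_{\theta_\kappa}.
\]
The function $\Theta$ is entire and is not a polynomial. On the unit polydisc the $j$-th term of $\theta_\kappa$ has norm at most $1/j!$. So $\theta_\kappa$ converges, and $M^\kappa$ is real analytic. By the first fact,
\begin{equation}\label{cong}
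\theta_\kappa\equiv\Theta(e^{d\kappa(I)}X).
\end{equation}
Since the maps $D$ preserve $I$ and $\cS$, it follows that $\theta_\kappa\equiv\theta_{\kappa'}\circ D_{(\kappa-\kappa')(I)}$. By Lemma \ref{class}(i), $M^\kappa$ and $M^{\kappa'}$ are formally equivalent, and they are biholomorphic if $\kappa-\kappa'$ converges.

Now let $F:M^\kappa\to M^{\kappa'}$ be any formal equivalence. By Lemma \ref{class}(ii) it preserves $I$. Together with \eqref{cong}, that lemma gives
\[
\Theta(v_1X)\equiv\Theta(v_2X),\qquad v_1=e^{d\kappa(I)},\quad v_2=\varepsilon\ell^de^{d\kappa'(I)},\qquad v_1,v_2\in\cS.
\]
At $t=x=0$, the coefficient of $X$ gives $v_2(0)=1$. Suppose that $v_1\ne v_2$. By the second fact, the terms of lowest order in $(t,x)$ give $Q_1X\Theta_X=Q_2$, where $Q_1\neq0$ and $Q_2$ are polynomials in $X$. This is impossible, since $\Theta_X$ is entire and transcendental.

Hence $\varepsilon=1$ and $\ell=e^{(\kappa-\kappa')(I)}$, which is the stated formula for $g=\ell^2w$. If $F$ converges, so does $\kappa-\kappa'$.
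\end{proof}

\begin{proof}[Proof of Theorem \ref{neg}(b)]
Now $n\ge4$, so the variable $x_1$ is available. Put
\[
\kappa=\sum_{l\ge2}\frac{I^l}{1-lx_1},\qquad c_j(x_1)=\delta_j\prod_{l=2}^{j^2}(1-lx_1)^{j^2},
\]
and define
\[
\Theta=X+x_1X^2+\sum_{j\ge2}c_j(x_1)X^{j^2},\qquad
\theta=X+x_1X^2+\sum_{j\ge2}c_j(x_1)X^{j^2}\big[e^{j^2d\kappa}\big]_{<j^2}.
\]
The factor $c_j$ clears all denominators in its bracket, so every term is a polynomial. Choose $\delta_j>0$ so small that both series have finite norm on the unit polydisc. At each base point with $X=t=0$ and $x_1\notin\{1/2,1/3,\dots\}$, the first fact gives
\[
\theta\equiv\Theta(e^{d\kappa}X,x_1).
\]
By Lemma \ref{class}(i), $M_\theta$ and $M_\Theta$ are formally equivalent at $0$.

Suppose that $F=(f,g,h,x'):\widehat M_\theta\to\widehat M_\Theta$ is a $C^\infty$ equivalence. It is holomorphic in $z$, so its real components depend only on $(w,t,x)$. It sends complex tangents to complex tangents, and its Taylor series at each of them is a formal equivalence. In particular it preserves the set of complex tangents with $s=\infty$, where $t=0$.

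Take such a point near $0$ with $x_1=c>0$ and $1/c\notin\mathbb Z$. There Lemma \ref{class}(ii) gives
\[
\Theta(v_1X,x_1)\equiv\Theta(v_2X,x_1'),\qquad v_1=e^{d\kappa},\quad v_2=\varepsilon\ell^d.
\]
The coefficients of $X$ and $X^2$ in the term of order zero show that $v_2=1$ and $x_1'=c$ at the base point. If $(v_2,x_1')\neq(v_1,x_1)$, the terms of lowest order give
\[
Q_1X\Theta_X(X,c)+Q_2\Theta_{x_1}(X,c)=Q_3
\]
with polynomials $Q_i(X)$ and $(Q_1,Q_2)\ne0$. The gaps between the exponents $j^2$ tend to infinity. So for all large $j$,
\[
j^2c_j(c)\,Q_1+\frac{dc_j}{dx_1}(c)\,Q_2=0,\qquad\text{that is,}\qquad
Q_1=Q_2\sum_{l=2}^{j^2}\frac{l}{1-lc}.
\]
The sum is unbounded as $j\to\infty$. Hence $Q_2=Q_1=0$, a contradiction.

Thus the smooth function $\log(g/w)$ has Taylor series $2\kappa$ at each of these points. Its Taylor coefficient of $t^{2l}w^{(d-2)l}$ along $w=t=0$ is therefore $2/(1-lx_1)$. This is unbounded as $x_1\to1/l$. For large $l$, that point lies in the domain of $F$, which contradicts smoothness.
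\end{proof}

\begin{proof}[Proof of Corollary \ref{borel}]
We use the standard zero--one law argument. In Theorem \ref{neg}(a), take $b_l=l!$, and choose $\kappa_l\in\{0,l!\}$ by independent fair coin tosses. By the iteration in Lemma \ref{twist}, each Taylor coefficient of the defining function of $M^\kappa$ depends on finitely many $\kappa_l$. Two of these germs are biholomorphic exactly when their sequences differ in finitely many places. By Kolmogorov's zero--one law, every Borel invariant is almost surely constant. So countably many invariants are simultaneously constant on a set of full measure. That set is uncountable, while each biholomorphic class contains only countably many of the sequences.
\end{proof}

\begin{remark}\label{last}
Let $n=3$. By the proof of Theorem \ref{neg}(a), every formal automorphism of $M^\kappa$ fixes $w$ and $t$. By Lemma \ref{class}(ii), there are only finitely many such automorphisms. If $Z\in\hol(M^\kappa,0)$, the flow of $wZ$ consists of automorphisms fixing $0$, so $Z=0$. Yet $M^\kappa$ admits divergent formal equivalences when the $b_l$ grow fast enough. The hypothesis of Theorem \ref{conv} therefore cannot be imposed at the origin alone.
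\end{remark}

\end{document}
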